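\documentclass[10pt,sigconf,nonacm]{acmart}
\usepackage{amsmath,amsthm,booktabs}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\rk}{\operatorname{rank}}
\newtheorem{remark}{Remark}

\begin{document}

\title{Choosing the Field: Tight Exponents for Span Programs and
Linear Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A span program represents a Boolean function by a list of vectors over a
field, and monotone span programs are equivalent to linear secret-sharing
schemes. We study how many vectors are needed for a function of $n$ bits
when the field may be chosen to suit the function. Over a fixed finite
field the answer is $2^{n/2}$ up to polynomial factors. For unrestricted
fields, the exponent in the lower bound has been $1/3$ since the work of
R\'onyai, Babai and Ganapathy in 2001. We show that the correct exponent
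is $1/2$. Almost every Boolean function needs size
$\Omega(2^{n/2}/\sqrt n)$, and almost every access structure needs total
share length $\Omega(2^{n/2}/n^{3/4})$, over all fields simultaneously.
For schemes whose reconstruction has fixed degree $d$, we obtain the
exponent $1/(d+1)$, again independently of the field. The proofs count
the possible ranks of a family of symbolic matrices, using only one minor
from each matrix.
\end{abstract}

\maketitle

\section{Introduction}

The standard way to show that some Boolean function is hard for a model
of computation is to compare the number of small programs with the number
of functions. This comparison breaks down when a program may contain
constants from a large field, since a single constant has room for an
entire truth table. What matters then is how much of this information the
model can read back.

In this paper we answer this question for span programs~\cite{KW93}, up
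to a constant factor in the number of bits over a wide range of sizes. A
span program attaches vectors to the literals of $n$ Boolean variables.
It accepts an input if the vectors of the true literals span a given
target. A program with $s$ vectors contains about $s^2$ field elements.
If the field is finite and fixed in advance, it follows that most
functions need $s=\Omega(2^{n/2})$, which is optimal. Our interest is in
the case where the field is selected \emph{after} the function, and may
be arbitrarily large or infinite. Here the known lower bounds have
exponent $1/3$~\cite{RBG01,BF20}. This leaves open whether a suitable
field saves an exponential factor in the worst case. We prove that it
does not.

The freedom to choose the field is relevant in several settings.

\begin{itemize}
\item \textbf{Long Secrets.}
In a linear secret-sharing scheme, the secret is one field element and
each share is a list of field elements. The information ratio, which is
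the size of the largest share divided by that of the secret, does not
charge for the size of the field. Shamir's scheme~\cite{Sha79} already
uses a field that grows with the number of parties.

\item \textbf{Cryptographic Protocols.}
Multiparty computation~\cite{CDM00} and attribute-based
encryption~\cite{GPSW06} use span programs over large fields, at a cost
that grows with the number of vectors.

\item \textbf{Algebraic Complexity.}
For particular functions, the choice of field changes monotone span
program size by a superpolynomial amount~\cite{BW05,PR18}. A lower bound
for one field therefore need not carry over to another.
\end{itemize}

\section{Preliminaries and Definitions}\label{sec:prelim}

Logarithms are to base $2$. We identify $x\in\{0,1\}^n$ with a subset of
$[n]=\{1,\dots,n\}$, and assume that $n$ is sufficiently large. We write
$W=\binom{n}{\lfloor n/2\rfloor}$ and use the standard estimate
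$W\ge 2^n/(2\sqrt n)$. A statement holds for \emph{almost all} members of
a family if the fraction of exceptions tends to $0$ as $n$ grows.

\medskip\noindent
\textbf{Computational Model.}
A \emph{span program} over a field $\F$ consists of vectors
$v_1,\dots,v_s\in\F^e$, each labelled by a literal $x_i$ or $\neg x_i$,
and a nonzero \emph{target} $\tau\in\F^e$. Its \emph{size} is $s$. A
vector is \emph{available} on input $x$ if its label is true. The program
outputs $1$ exactly when $\tau$ lies in the span of the available
vectors. It is \emph{monotone} if no label is negated.

For example, over $\F_5$ take
\[
\tau=\begin{bmatrix}1\\0\end{bmatrix},\quad
v_1=\begin{bmatrix}1\\1\end{bmatrix},\quad
v_2=\begin{bmatrix}1\\2\end{bmatrix},\quad
v_3=\begin{bmatrix}1\\3\end{bmatrix},
\]
with $v_i$ labelled by $x_i$. No single $v_i$ spans $\tau$ and any two
do, so this program computes the majority of three bits.

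\subsection{Problem Definitions}

An \emph{access structure} is a nonconstant monotone function
$f:\{0,1\}^n\to\{0,1\}$. A set $x$ of parties is \emph{authorized} if
$f(x)=1$. A \emph{secret-sharing scheme} for $f$ is a randomized map from
a secret to $n$ shares. The shares of an authorized set must determine
the secret. The joint distribution of the shares of any other set must
not depend on the secret. We consider three measures.

\begin{itemize}
\item \textbf{Span program size.}
Let $\SP_\F(f)$ be the least size of a span program for $f$ over $\F$.
Let $\SP(f)=\min_\F \SP_\F(f)$, where $\F$ ranges over all fields.

\item \textbf{Length of linear schemes.}
A monotone span program over a finite field defines a \emph{linear
scheme}. The dealer picks a uniform $u\in\F^e$ such that
$\langle\tau,u\rangle$ is the secret, and gives $\langle v_j,u\rangle$ to
the party that labels $v_j$. This scheme realizes the function computed
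by the program~\cite{KW93,Bei96}. The \emph{length} of a share is its
number of field elements, so the total length is the size of the program.

\item \textbf{Length under degree-$d$ reconstruction.}
Here the secret ranges over $\F^\kappa$ for a finite field $\F$ and some
$\kappa\ge1$. The shares are lists of field elements, and the sharing map
is arbitrary. Each authorized set must recover each coordinate of the
secret by a polynomial of degree at most $d$ in its shares. The case
$d=1$ includes linear and multilinear schemes.
\end{itemize}

A \emph{$t$-slice}, for $1\le t<n$, is an access structure that is $0$ on
sets smaller than $t$ and $1$ on sets larger than $t$. There are
$2^{\binom nt}$ of them. In particular, there are at least $2^W$ access
structures.

\subsection{Related Work}

Span programs were introduced by Karchmer and Wigderson~\cite{KW93}. For
a fixed finite field, direct enumeration shows that almost all access
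structures need size $2^{n/2-o(n)}$; see Babai, G\'al and
Wigderson~\cite{BGW99}. As a bound on the number of vectors, this loses a
factor $\sqrt{\log|\F|}$ and becomes empty for very large fields.

The closest work to ours is that of R\'onyai, Babai and
Ganapathy~\cite{RBG01}. They bounded the number of zero patterns of a
sequence of polynomials, and deduced a lower bound with exponent $1/3$
over any given field. Nelson~\cite{Nel18} extended their count to all
fields at once, and showed that there are $2^{O(s^3)}$ representable
matroids on $s$ elements. Beimel and Farr\`as~\cite{BF20} used this to
show that almost all access structures need linear schemes of length
$2^{n/3-o(n)}$, whichever finite field is used. Our counting lemma
combines the triangularity argument of~\cite{RBG01} with Nelson's method
for handling all characteristics. The new step is to apply them to ranks
instead of to individual minors.

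For upper bounds, Nir~\cite{Nir26} recently improved the linear scheme of
Applebaum and Nir~\cite{AN21}. He showed that over every finite field,
every access structure has a linear scheme with at most
$2^{\lceil n/2\rceil-1}+1$ field elements per share. This determines the
exponent for each fixed finite field. Our results show that his exponent
remains optimal when the field depends on the access structure.

Beimel, Othman and Peter~\cite{BOP21} studied schemes with polynomial
reconstruction, and proved lower bounds with exponent $1/(d+1)$ on the
share size in bits. We use their idea of describing such a scheme by a
few of its outcomes. Finally, Pitassi and Robere~\cite{PR18} proved
$2^{\Omega(n)}$ monotone lower bounds over every field for explicit
functions. Their bounds do not reach the exponents considered here, and
ours are not explicit.

\section{Contributions}

The loss in the earlier bounds can be traced to one step. The function
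computed by a span program of size $s$ is determined by the matroid of
its vectors, that is, by which of $2^{\Theta(s)}$ minors vanish. A
zero-pattern bound charges each of the $s^2$ parameters the logarithm of
the number of polynomials, for a total of order $s^3$ bits. However, the
function depends only on the ranks of $2^{n+1}$ sets of vectors, and in
the relevant range $n$ is logarithmic in $s$. We show that the charge can
be reduced to $O(n)$ bits per parameter, although each rank depends on
exponentially many minors.

\subsection{Summary of Results}

\begin{itemize}
\item In Section~\ref{sec:span} we show that at most $2^{7ns^2}$
functions have a span program of size $s$ over some field. Hence almost
all functions have $\SP(f)=\Omega(2^{n/2}/\sqrt n)$.

\item Section~\ref{sec:sharing} treats secret sharing. Almost all access
structures need linear schemes of total length $\Omega(2^{n/2}/n^{3/4})$
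over every field. We also give a bound on the largest share for slices,
and a bound of $2^{n/(d+1)-o(n)}$ field elements for degree-$d$
reconstruction.

\item In Section~\ref{sec:upper} we show that the count $2^{O(ns^2)}$ is
tight for $10n\le s\le2^{n/3}$. Thus a field element can carry
$\Theta(n)$ usable bits, and no more.
\end{itemize}

\subsection{Rank Patterns}\label{sec:patterns}

A \emph{$(k,m,r,d)$-system}, for positive integers $k,m,r,d$, is a list
of matrices $M_1,\dots,M_m$ with at most $r$ rows each. Every entry is
either $0$ or a monomial, with coefficient $1$ and degree at most $d$, in
variables $T_1,\dots,T_k$. The number of columns is unrestricted, and a
matrix without columns has rank $0$.

\begin{definition}[Rank pattern]
A vector $\rho\in\{0,\dots,r\}^m$ is a \emph{rank pattern} of the system
if there are a field $\F$ and a point $a\in\F^k$ such that
$\rk M_i(a)=\rho_i$ for all $i$.
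\end{definition}

Different patterns may be realized over different fields.

\begin{lemma}\label{lem:patterns}
The number $N$ of rank patterns of a $(k,m,r,d)$-system satisfies
\[
N\le 3mr^2\binom{mrd+k}{k}\le(2mrd)^{k+2}.
\]
\end{lemma}

\begin{proof}
For each pattern $\rho$, fix a field $\F_\rho$ and a point
$a_\rho\in\F_\rho^k$ that realize it. For each $i$, choose one
$\rho_i\times\rho_i$ minor of $M_i$ that is nonzero at $a_\rho$, taking
the empty minor to be $1$. Let $g_\rho\in\Z[T_1,\dots,T_k]$ be the product
of these $m$ minors. Then $g_\rho$ has degree at most $mrd$, and the
absolute values of its coefficients sum to at most $H=(r!)^m$.

By construction $g_\rho(a_\rho)\ne0$. If $g_\rho(a_\sigma)\neq0$ for a
pattern $\sigma$, then every $M_i(a_\sigma)$ has a nonzero minor of order
$\rho_i$. Therefore
\begin{equation}\label{eq:triangular}
g_\rho(a_\sigma)\ne0\quad\Longrightarrow\quad
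\rho_i\le\sigma_i\ \text{ for all }i.
\end{equation}

We claim that the $2^N$ subset sums of the polynomials $g_\rho$ are
distinct. Otherwise $\sum_\rho\varepsilon_\rho g_\rho=0$ in
$\Z[T_1,\dots,T_k]$ for coefficients $\varepsilon_\rho\in\{-1,0,1\}$ that
are not all zero. Among the patterns with nonzero coefficient, let
$\sigma$ be minimal in the coordinatewise order. Evaluate the identity at
$a_\sigma$. By~\eqref{eq:triangular}, only the term
$\pm g_\sigma(a_\sigma)$ survives. It is nonzero in $\F_\sigma$, whatever
the characteristic. This contradiction proves the claim.

There are $B=\binom{mrd+k}{k}$ monomials of degree at most $mrd$, and the
coefficients of each subset sum are integers in $[-NH,NH]$. Hence
$2^N\le(3NH)^B$. Using $N\le(r+1)^m$ and $(r+1)!\le2^{r^2}$, we get
\[
\log(3NH)\le2+m\log\big((r+1)!\big)\le3mr^2 .
\]
This gives the first inequality. The second follows from
$B\le(mrd+1)^k$ and $3mr^2\le(2mrd)^2$.
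\end{proof}

\subsection{Overview of Lower Bound Arguments}

Each lower bound has three steps. First, we describe a small program or
scheme by a short labelling and $k$ field elements. Second, we express
the value of the function at each input as a comparison of two ranks in a
system that depends only on the labelling. Third, we apply
Lemma~\ref{lem:patterns} and compare the result with the number of
functions in the family. The applications differ mainly in how small $k$
can be made.

\section{Lower Bounds for Span Programs}\label{sec:span}

We begin with the count from which our main lower bounds follow.

\begin{theorem}\label{thm:count}
Let $2\le s\le2^n$. At most $2^{7ns^2}$ functions
$f:\{0,1\}^n\to\{0,1\}$ satisfy $\SP(f)\le s$.
\end{theorem}

\begin{proof}
Take a program for $f$ of size at most $s$, and add zero vectors until
its size is exactly $s$. We may assume that the ambient space is $\F^s$.
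Indeed, if $f$ is not identically zero, then the target lies in the span
of the $s$ vectors, and this span embeds in $\F^s$. The zero function is
computed in $\F^s$ by $s$ zero vectors.

Fix one of the $(2n)^s$ labellings. Replace the coordinates of
$v_1,\dots,v_s$ and $\tau$ by $k=s(s+1)$ distinct variables. For each
input $x$, let $M_x$ be the matrix whose columns are the available
vectors, and let $M'_x$ be $M_x$ with the target appended. These matrices
form a $(k,2^{n+1},s,1)$-system.

A program with this labelling is a point $a\in\F^k$. It accepts $x$
exactly when $\rk M_x(a)=\rk M'_x(a)$. So the labelling and the rank
pattern together determine $f$. By Lemma~\ref{lem:patterns}, the
logarithm of the number of functions is at most
\[
s\log(2n)+(s^2+s+2)\log(2^{n+2}s).
\]
The first term is at most $ns^2$. The second is at most $2s^2\cdot3n$.
\end{proof}

\begin{corollary}\label{cor:all}
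All but a $2^{-2^{n-1}}$ fraction of the functions
$f:\{0,1\}^n\to\{0,1\}$ satisfy
\[
\SP(f)>\frac{2^{n/2}}{4\sqrt n}.
\]
\end{corollary}

\begin{proof}
For $s=\lfloor2^{n/2}/(4\sqrt n)\rfloor$ we have $7ns^2\le2^{n-1}$, while
there are $2^{2^n}$ functions.
\end{proof}

\noindent
The same comparison applies to monotone functions, even if the program is
allowed to use negated labels.

\begin{corollary}\label{cor:monotone}
All but a $2^{-W/2}$ fraction of the access structures on $n$ parties
satisfy
\[
\SP(f)>\frac14\sqrt{\frac Wn}\ge\frac{2^{n/2}}{6n^{3/4}}.
\]
\end{corollary}

\begin{proof}
For $s=\lfloor\frac14\sqrt{W/n}\rfloor$ we have $7ns^2\le W/2$, while
there are at least $2^W$ access structures. The last inequality uses
$W\ge2^n/(2\sqrt n)$.
\end{proof}

\begin{remark}[Commutative rings]
Let $R$ be a nonzero commutative ring with identity. Say that a program
with vectors in $R^e$ computes $f$ if two conditions hold. When $f(x)=1$,
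the target is an $R$-linear combination of the available vectors. When
$f(x)=0$, some linear form vanishes on the available vectors and is $1$
on the target. Both conditions survive reduction modulo a maximal ideal.
So the bounds above hold over all such rings as well.
\end{remark}

Table~\ref{tab:summary} compares these bounds with earlier ones.

\begin{table}[t]
\centering
\caption{Worst-case size when the field may depend on the function.
Earlier lower bounds follow from~\cite{RBG01,Nel18,BF20}. The monotone
upper bound is from~\cite{Nir26}.}
\label{tab:summary}
\small
\begin{tabular}{lll}
\toprule
& General & Monotone\\
\midrule
Earlier lower bound & $2^{n/3-o(n)}$ & $2^{n/3-o(n)}$\\
This paper & $\Omega(2^{n/2}/n^{1/2})$ & $\Omega(2^{n/2}/n^{3/4})$\\
Upper bound & $O(2^{n/2})$ & $O(n2^{n/2})$\\
\bottomrule
\end{tabular}
\end{table}

\section{Secret-Sharing Problems}\label{sec:sharing}

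We now state the consequence for linear schemes, and then adapt the
argument to slices and to nonlinear reconstruction.

\subsection{General Access Structures}

\begin{theorem}\label{thm:linear}
Let $\lambda(f)$ be the least information ratio of a linear scheme for
$f$, minimized over all finite fields. Then
\[
\log\lambda(f)=n/2\pm O(\log n)
\]
for almost all access structures $f$, and also in the worst case.
\end{theorem}

\begin{proof}
The largest share has at least a $1/n$ fraction of the total length. So
Corollary~\ref{cor:monotone} gives $\lambda(f)\ge2^{n/2}/(6n^{7/4})$ for
almost all $f$. By Nir's theorem~\cite{Nir26},
$\lambda(f)\le2^{\lceil n/2\rceil-1}+1$ for every $f$.
\end{proof}

\subsection{Slices}\label{sec:slices}

A $t$-slice is determined by its values on sets of size $t$, and each
such set holds only a small part of the program. This lets us reduce the
ambient dimension before counting. We use the following standard fact,
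whose proof is in Appendix~\ref{app:projection}.

\begin{lemma}\label{lem:projection}
Let $\F$ be infinite, and let $V_1,\dots,V_q\subseteq\F^e$ be subspaces
of dimension at most $r$. Some linear map $\F^e\to\F^r$ is injective on
each $V_j$.
\end{lemma}

\begin{theorem}\label{thm:slices}
Let $1\le t<n$ and $U=\binom nt$. Let $\ell$ be a positive integer with
$\ell^2\le U/(40\,tn\log U)$. Then at most a $2^{-U/2}$ fraction of the
$t$-slices have a linear scheme, over any field, in which every share has
length at most $\ell$.
\end{theorem}

\begin{proof}
Consider the monotone span program of such a scheme, padded so that every
party has exactly $\ell$ vectors. Ranks do not change under field
extension, so we may assume that $\F$ is infinite.

For each set $x$ of size $t$, let $V_x$ be the span of the target and the
vectors of $x$. Its dimension is at most $r=t\ell+1$. Apply
Lemma~\ref{lem:projection} to these subspaces, and replace the vectors
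and the target by their images in $\F^r$. This preserves the output on
every set of size $t$.

The new program has $k=r(n\ell+1)$ coordinates and a fixed labelling. The
matrices $M_x$ and $M'_x$ from the proof of Theorem~\ref{thm:count}, for
$|x|=t$, form a $(k,2U,r,1)$-system. Its rank pattern determines the
slice.

We have $k+2\le4tn\ell^2$. Since $t<n\le U$ and $\ell\le U$, we also have
$r\le U^2$ and $4Ur\le U^5$. By Lemma~\ref{lem:patterns}, the logarithm
of the number of slices obtained is at most $20\,tn\ell^2\log U\le U/2$.
There are $2^U$ slices in total.
\end{proof}

\noindent
For fixed $t\ge2$, almost every $t$-slice therefore needs a share of
length $\Omega(n^{(t-1)/2}/\sqrt{\log n})$ over every field.

\subsection{Polynomial Reconstruction}

A scheme with an arbitrary sharing map need not have a short description.
Nevertheless, as in~\cite{BOP21}, a few of its outcomes suffice to
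identify the authorized sets.

\begin{theorem}\label{thm:degree}
For every $d\ge1$ there is a constant $c_d>0$ such that the following
holds for all but a $2^{-W/2}$ fraction of access structures. Every
scheme with degree-$d$ reconstruction, over any finite field and with any
secret dimension $\kappa$, has total length at least
\[
c_d\left(2^n/n^{3/2}\right)^{1/(d+1)}.
\]
\end{theorem}

\begin{proof}
Consider a scheme for $f$ of total length at most $s$, where
$1\le s\le2^n$. Pad the shares with zeros so that the total length is
exactly $s$. Fix one of the $n^s$ assignments of the $s$ coordinates to
parties.

An \emph{outcome} is a tuple $(z_0,z_1,\dots,z_s)$, where $z_0$ is the
first coordinate of a secret, and $(z_1,\dots,z_s)$ occurs with positive
probability when that secret is shared. Its \emph{lift} lists $z_0$ and
the values of all monomials of degree at most $d$ in $z_1,\dots,z_s$. A
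lift has at most $r=(s+1)^d+1$ entries. Hence there are $r$ outcomes,
possibly with repetitions, whose lifts span the lifts of all outcomes.
They are specified by $k=r(s+1)$ field elements.

For a set $x$ of parties, define a matrix $M_x$ with one row for each
selected outcome. Its columns hold the monomials of degree at most $d$ in
the coordinates assigned to $x$. Let $M'_x$ be $M_x$ with the column of
values $z_0$ appended. We claim that $f(x)=1$ exactly when these two
matrices have equal rank.

\medskip\noindent
\textbf{Case 1: $f(x)=1$.}
The reconstruction polynomial expresses the appended column as a linear
combination of the columns of $M_x$. So the ranks are equal.

\medskip\noindent
\textbf{Case 2: $f(x)=0$.}
Suppose that the ranks are equal. Then some polynomial $P$ of degree at
most $d$ in the shares of $x$ satisfies $z_0=P$ on the selected outcomes.
This is a homogeneous linear equation in the entries of the lift, so it
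holds on every outcome. The shares of $x$ then determine the first
coordinate of the secret, which contradicts privacy.

\medskip\noindent
\textbf{Counting.}
With the $k$ field elements treated as variables, the matrices form a
$(k,2^{n+1},r,d)$-system that depends only on the assignment. By
Lemma~\ref{lem:patterns}, the logarithm of the number of access
structures obtained is at most
\[
s\log n+(k+2)\log(2^{n+2}rd)\le C_d\,ns^{d+1}
\]
for a constant $C_d\ge1$. This is at most $W/2$ when
$s=\lfloor(W/(2C_dn))^{1/(d+1)}\rfloor$. The theorem follows from
$W\ge2^n/(2\sqrt n)$.
\end{proof}

\begin{remark}
Take $d=1$. For almost all access structures, every multilinear scheme
whose secret consists of $2^{o(n)}$ field elements has information ratio
at least $2^{n/2-o(n)}$, however large the field is.
\end{remark}

\section{Upper Bounds via Table Lookup}\label{sec:upper}

Theorem~\ref{thm:count} allows $O(n)$ bits per field element, whereas a
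fixed finite field allows $O(1)$. We now show that this difference is
real. The construction is the classical one for parity branching
programs, in which two decision trees address the rows and columns of a
table (see~\cite{Juk12}). We add a comparison of the table entry with a
linear form in the remaining input bits.

\begin{lemma}\label{lem:lookup}
Split the input as $(x,y,z)$, with $a_1$, $a_2$ and $b$ bits
respectively. Let $A:\{0,1\}^{a_1}\times\{0,1\}^{a_2}\to\F$ and
$\gamma_1,\dots,\gamma_b\in\F$. Define $f(x,y,z)=1$ exactly when
$A(x,y)\ne\sum_j\gamma_jz_j$. Then
\[
\SP_\F(f)\le4(2^{a_1}+2^{a_2})+2b.
\]
\end{lemma}

\begin{proof}
Take a space with the following basis: $p_u$ for binary strings $u$ of
length at most $a_1$, $q_w$ for binary strings $w$ of length at most
$a_2$, and $h_1,\dots,h_b$. Write $\epsilon$ for the empty string and
$w^-$ for $w$ without its last bit. Put $\tau=q_\epsilon$ and
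$h_{b+1}=0$. On input $(x,y,z)$ we make the following vectors available:
\begin{align*}
&p_u-p_{ux_{|u|+1}} && (|u|<a_1),\\
&p_u-\textstyle\sum_{|w|=a_2}A(u,w)\,q_w && (|u|=a_1),\\
&q_w-\mathbf 1[w_{|w|}=y_{|w|}]\,q_{w^-} && (1\le|w|\le a_2),\\
&h_j-h_{j+1}-\gamma_jz_j\tau && (1\le j\le b),
\end{align*}
together with the extra vector $p_\epsilon-h_1$. Each depends on at most
one input bit, so it can be supplied by two vectors with complementary
labels. This gives the stated size.

Order the basis as follows: the $p_u$ by increasing length, the $q_w$
with $w\ne\epsilon$ by decreasing length, then $h_1,\dots,h_b$, and
finally $\tau$. Every basis element other than $\tau$ is the leading term
of exactly one displayed vector. So the displayed vectors span a
hyperplane that does not contain $\tau$.

Modulo this hyperplane, $q_w$ equals $\tau$ if $w$ is a prefix of $y$,
and equals $0$ otherwise. Hence $p_\epsilon\equiv A(x,y)\tau$. Also
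$h_1\equiv(\sum_j\gamma_jz_j)\tau$. The extra vector therefore brings
$\tau$ into the span exactly when $A(x,y)\ne\sum_j\gamma_jz_j$.
\end{proof}

Taking $b=0$ and letting $A$ be the truth table recovers the known bound
$\SP_\F(f)=O(2^{n/2})$ for every function and field. Together with
Corollary~\ref{cor:all}, this determines the worst-case value of $\SP$ up
to a factor $O(\sqrt n)$. Taking $b$ large instead matches
Theorem~\ref{thm:count}.

\begin{theorem}\label{thm:tight}
For $10n\le s\le2^{n/3}$, the number of functions on $n$ bits with
$\SP(f)\le s$ is $2^{\Theta(ns^2)}$.
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:count}. For the lower bound, choose
$a$ with $s/20<2^a\le s/10$, and put $b=n-2a\ge n/3$. For each map
$g:\{0,1\}^{2a}\to\{0,1\}^b$, define
\[
f_g(x,y,z)=1\quad\Longleftrightarrow\quad z\ne g(x,y).
\]
Let $\gamma_1,\dots,\gamma_b\in\F_{2^n}$ be linearly independent over
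$\F_2$, and set $A(x,y)=\sum_j\gamma_j\,g(x,y)_j$.
Lemma~\ref{lem:lookup} gives a program for $f_g$ of size at most
$8\cdot2^a+2n\le s$. The functions $f_g$ are distinct, and there are
$2^{b4^a}\ge2^{ns^2/1200}$ of them.
\end{proof}

\medskip\noindent
\textbf{Illustration of Bounds.}
Consider the functions $f_g$ for $\log n\le a\le n/3$. There are at least
$2^{n4^a/3}$ of them, and each has size at most $10\cdot2^a$ over
$\F_{2^n}$. By Theorem~\ref{thm:count}, at most $2^{n4^a/7}$ functions
have size at most $2^a/7$ over some field. So $\SP(f_g)=\Theta(2^a)$ for
almost all $g$.

Over $\F_2$, at most $2^{s(s+1)}(2n)^s\le2^{3s^2}$ functions have size at
most $s$, provided that $s\ge\log(2n)$. So almost all $f_g$ need size
greater than $2^a\sqrt n/5$ over $\F_2$. For this family, a field
extension saves a factor $\Omega(\sqrt n)$, and our lower bound is tight
up to a constant.

\section{Concluding Remarks}

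We have shown that span programs and linear secret-sharing schemes have
worst-case exponent $1/2$, even when the field is tailored to the
function. The same exponent holds for almost all functions and almost all
access structures. Polynomial gaps remain: a factor $\sqrt n$ for general
span programs, and a factor $n^{7/4}$ for monotone ones. By
Theorem~\ref{thm:tight}, the factor $n$ in our count cannot be removed in
general. The examples that show this have very few zeros, however, and we
do not know whether a large field saves more than a constant factor for a
typical function. It also remains open to attain the exponent $1/2$ with
an explicit monotone function.

\appendix

\section{Omitted Proofs}

\subsection{Omitted Proof for Section~\ref{sec:slices}}
\label{app:projection}

\begin{lemma}[Restated Lemma~\ref{lem:projection}]
Let $\F$ be infinite, and let $V_1,\dots,V_q\subseteq\F^e$ be subspaces
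of dimension at most $r$. Some linear map $\F^e\to\F^r$ is injective on
each $V_j$.
\end{lemma}

\begin{proof}
Let $X$ be an $r\times e$ matrix of variables. For each $j$, let $B_j$ be
a matrix whose columns form a basis of $V_j$, and let $P_j$ be the
determinant of the first $\dim V_j$ rows of $XB_j$. Since $B_j$ has a
left inverse, $P_j$ is a nonzero polynomial. The product $P_1\cdots P_q$
is therefore nonzero. As $\F$ is infinite, it takes a nonzero value at
some matrix over $\F$. That matrix is injective on every $V_j$.
\end{proof}

\end{document}
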